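\documentclass[oneside,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\sph}{\mathbf{S}}
\newcommand{\tS}{\widetilde{\mathbf{S}}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BPn}[1]{\mathrm{BP}\langle #1\rangle}
\newcommand{\Hrm}{\mathrm{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cot}{\mathbin{\square}}
\DeclareMathOperator{\Thick}{Thick}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
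\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{recollection}[theorem]{Recollection}
\numberwithin{equation}{section}

\begin{document}

\title{The motivic Hahn-Wilson conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the thick subcategory generated by $\BPn{n}$ at every prime and every height. It consists of the retracts of spectra with a filtration, linear over the Adams-Novikov filtration of the sphere, whose associated graded is finite modulo $(p,v_1,\dots,v_n)$. Thus the Hahn-Wilson conjecture, which is false in general, holds for realizations of motivic fp-spectra. As a corollary, the algebraic $K$-theory of the Adams summand is finitely built from $\BPn{2}$. In the course of the proof we show that $\BPn{n}$ is determined by its cohomology also at the prime $2$.
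\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper gives a finiteness condition which is necessary and sufficient for a spectrum to be built from $\BPn{n}$ by finitely many cones and retracts. The result is global, and it has no restriction on the prime or the height. We apply it to topological cyclic homology, to spectra with sparse homology, and to the $K(n)$-local sphere. The main computational input is a vanishing theorem for operations on $\BPn{n}$, which also settles the uniqueness of this spectrum at $p=2$.

\subsection{Motivation: The Hahn-Wilson conjecture and its failure}

Following Mahowald and Rezk \cite{MR}, a bounded below $p$-complete spectrum $X$ has \emph{fp-type $\leq n$} if $\pi_*(V\otimes X)$ is finite for a finite complex $V$ of type $n+1$. The basic example is the $p$-complete truncated Brown-Peterson spectrum $\BPn{n}$. Hahn and Wilson, who produced further examples from algebraic $K$-theory \cite{HW}, proposed that up to finite constructions there are no others.

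\begin{conjecture}[Hahn-Wilson, see {\cite[Conjecture 1.1]{LP}}]
\label{conj:hw}
Every spectrum of fp-type $\leq n$ belongs to the thick subcategory $\Thick(\BPn{n})$.
\end{conjecture}

The cases $n\leq 0$ are elementary. Lee and Pstr\k{a}gowski \cite{LP} proved the case $n=1$. They deduced it from a $K(n)$-local theorem, valid at all heights, which extends a height one result of Hahn and Mitchell \cite{HM}. Their theorem says that a $K(n)$-local spectrum $X$ lies in the thick subcategory generated by Morava $E$-theory exactly when either of the following holds:
\begin{enumerate}
\item $\pi_*(V\otimes X)$ is degreewise finite for $V$ of type $n$,
\item $E^*X$ is finitely generated over $E^*E$.
\end{enumerate}
They suggested that Conjecture \ref{conj:hw} might follow for spectra satisfying the telescope conjecture \cite[Remark 5.1]{LP}. A recent preprint of OpenAI \cite{OAI1} rules this out. For all sufficiently large $p$, it constructs a spectrum $X$ of fp-type $2$ with $L_2^fX\simeq L_2X$ which is not in $\Thick(\BPn{2})$.

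So a condition on homotopy groups, as in (1), does not characterize $\Thick(\BPn{n})$. We show that a condition on the algebraic side of the Adams-Novikov spectral sequence, in the spirit of (2), does.

\subsection{Motivic fp-spectra}

Let $\tS$ be the $p$-local sphere with its even filtration,
\[
\tS^w=\Tot\,\tau_{\geq 2w}\big(\MU_{(p)}^{\otimes\bullet+1}\big).
\]
After $p$-completion, modules over this filtered ring are the cellular $\mathbf{C}$-motivic spectra \cite{GIKR,Pst}. The associated graded of such a module is a derived $\BP_*\BP$-comodule. It can therefore be tensored with $V_n=\BP_*/(p,v_1,\dots,v_n)$, whether or not a Smith-Toda complex exists.

\begin{definition}
\label{def:fp}
A filtered $\tS$-module $Y=(\cdots\to Y^{w+1}\to Y^w\to\cdots)$ is a \emph{motivic fp-spectrum of type $\leq n$} if
\begin{enumerate}
\item each $Y^w$ is $p$-complete and $\varprojlim Y^w=0$,
\item $\gr^wY=0$ for $w\ll0$,
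\item the bigraded group $M(Y)=\pi_{*,*}(\gr Y\otimes V_n)$ is finite.
\end{enumerate}
Its \emph{realization} $|Y|$ is the spectrum $Y^w$ for $w\ll0$.
\end{definition}

\begin{example}
The filtration $\tB=\tau_{\geq 2*}\BPn{n}$ has $M(\tB)=\Fp$.
\end{example}

\begin{example}
Suppose that $X$ is bounded below and has even $\BP$-homology. For the Adams-Novikov filtration of $X$, condition (3) asks that
\[
\Ext_{\BP_*\BP}\big(\BP_*,\ \BP_*X\otimes^{L}_{\BP_*}V_n\big)
\]
be finite. Informally, Conjecture \ref{conj:hw} assumes that an $E_\infty$-page is finite, while Definition \ref{def:fp} assumes that an $E_2$-page is.
\end{example}

Our main result is the following.

\begin{theorem}
\label{thm:main}
Let $p$ be any prime and let $n\geq1$. For a $p$-complete spectrum $X$, the following are equivalent:
\begin{enumerate}
\item $X$ belongs to $\Thick(\BPn{n})$,
\item $X$ is a retract of $|Y|$ for a motivic fp-spectrum $Y$ of type $\leq n$,
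\item $X\otimes F$ satisfies (2) for some finite complex $F$ of type $0$.
\end{enumerate}
\end{theorem}

The substance is that (2) implies (1). No telescope hypothesis is made; the telescope conjecture for $|Y|$ is a consequence. Filtrations as in (2) often arise for reasons unrelated to $\BPn{n}$, and this gives cases of Conjecture \ref{conj:hw} above height one which, to our knowledge, are new.

\begin{corollary}
\label{cor:applications}
The following hold.
\begin{enumerate}
\item At every prime, the $p$-completions of $\mathrm{TC}(\ell)$ and $\mathrm{K}(\ell_p)$ lie in $\Thick(\BPn{2})$, where $\ell$ is the connective Adams summand.
\item Let $2p-2>n^2+n$, and let $X$ have fp-type $\leq n$. If $L_n^fX\simeq L_nX$ and $E(n)_*X$ is concentrated in degrees divisible by $2p-2$, then $X\in\Thick(\BPn{n})$.
\item Let $(p-1)\nmid n$, and suppose that the cohomology groups $\Hrm^s(\mathbf{G}_n,E_t/p)$ of the Morava stabilizer group are finite. Then $\tau_{\geq0}L_{K(n)}\sph\in\Thick(\BPn{n})$.
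\end{enumerate}
\end{corollary}

The finiteness assumed in (3) is proved for all $p$ and $n$ in the preprint \cite{OAI2}. By \cite{OAI1}, the sparseness assumption in (2) cannot be dropped.

\begin{remark}
We do not decide Conjecture \ref{conj:hw} itself for $n\geq3$, or for $n=2$ at small primes. Theorem \ref{thm:main} turns it into the question of whether every fp-spectrum has a suitable filtration, up to retracts. The spectra of \cite{OAI1} have none.
\end{remark}

\subsection{Operations on truncated Brown-Peterson spectra}

To build a spectrum out of $\BPn{n}$, one needs maps from $\BPn{n}$ into it. The obstructions come from the Milnor primitives $Q_j$ with $j>n$, which contribute to the cohomology of $\BPn{n}$ in infinitely many degrees. Theorem \ref{thm:vanishing} shows that these contributions cancel in the range we need. It has the following consequence.

\begin{theorem}
\label{thm:unique}
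Let $p$ be any prime. A bounded below $p$-complete spectrum of finite type whose cohomology is isomorphic to $\Hrm^*(\BPn{n};\Fp)$ as a module over the Steenrod algebra is equivalent to $\BPn{n}$.
\end{theorem}

For $p>2$, and for $p=2$ with $n\leq3$, this is a theorem of Lee \cite{Lee}, following Angeltveit and Lind \cite{AL}. Lee obtains it from a vanishing line for odd classes in an Adams spectral sequence, and Theorem \ref{thm:vanishing} is a statement of that kind. The remaining cases are recorded as open in \cite{LP}. Our proof is uniform in $p$. It interprets the $\Ext$-groups as the cohomology of vector bundles on $\PP^n$, and estimates them with the Buchsbaum-Rim complex.

We now outline the proof of Theorem \ref{thm:main}. Discarding finitely many graded pieces of $Y$ does not affect the problem, and it confines $M(Y)$ to a range of weights shorter than the weight of $v_{n+1}$. After tensoring with one fixed finite complex, the homology of any such $Y$ is finitely built from that of $\BPn{n}$ (Proposition \ref{prop:homology}). The vanishing theorem then lets us attach finitely many copies of $\tB$ to kill the lowest homological degree of $M(Y)$. We repeat this until the map from $Y$ to the result is forced to be null.

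Several ideas here are borrowed. The last step imitates the proof that a pseudo-coherent complex of finite Tor-amplitude is perfect. The truncation is modelled on that of graded modules over a polynomial ring. The finite complex is a variant of a construction of J.~Smith, see \cite[Appendix C]{Rav}.

\section{Algebraic preliminaries}

In this section we prove the vanishing theorem. Throughout the paper we fix a prime $p$ and an integer $n\geq1$, and put
\[
\sigma=\sum_{i=1}^n(p^i-1).
\]
Note that $\sigma<p^{n+1}-1$, also when $p=2$.

\subsection{The algebraic dual Steenrod algebra}

\begin{notation}
Bidegrees are written $(c,w)$. We call $c$ the \emph{Chow degree} and $w$ the \emph{weight}; the topological degree is $2w+c$. At every prime, let
\[
\cA=P\otimes\Lambda(\tau_0,\tau_1,\dots),\qquad P=\Fp[t_1,t_2,\dots],
\]
with $|t_i|=(0,p^i-1)$ and $|\tau_i|=(1,p^i-1)$. Setting $t_0=1$, the coproduct is
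\[
\Delta t_j=\sum_i t_i\otimes t_{j-i}^{p^i},\qquad
\Delta\tau_j=1\otimes\tau_j+\sum_i\tau_i\otimes t_{j-i}^{p^i}.
\]
We use the usual finite quotient Hopf algebras
\[
P(m)=\Fp[t_1,\dots,t_m]/(t_i^{p^{m+1-i}}),\quad
\Lambda(m)=\Lambda(\tau_0,\dots,\tau_m),\quad A(m)=P(m)\otimes\Lambda(m).
\]
The Hopf algebra $\cA$ is cofree over $\Lambda(m)$ and over $A(m)$, and $P$ is cofree over $P(m)$. Finally, we put
\[
\cB=\cA\cot_{\Lambda(n)}\Fp=P\otimes\Lambda(\tau_{n+1},\tau_{n+2},\dots).
\]
\end{notation}

\begin{notation}
For objects $N,N'$ of the bounded derived category of comodules, write $N\langle s,w\rangle=\Sigma^{s,w}N[-s]$ and
\[
\cE_{c,w}(N,N')=\bigoplus_s\Hom\big(N\langle s,w\rangle[c],N'\big).
\]
If $N$ and $N'$ are comodules, this is $\bigoplus_s\Ext^s(\Sigma^{c+s,w}N,N')$. For example, over $\Lambda(m)$ the ring $\cE_{*,*}(\Fp,\Fp)$ is
\[
S_m=\Fp[v_0,\dots,v_m],
\]
where $v_i$ has $s=1$, Chow degree $0$ and weight $p^i-1$. We abbreviate $S=S_n$.
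\end{notation}

\subsection{Positive vector bundles}

Let $\PP^n=\operatorname{Proj}S$, formed using the grading by $s$. All sheaves are equivariant for the torus action given by the weight, so that $\Hrm^i_*(\cV)=\bigoplus_s\Hrm^i(\PP^n,\cV(s))$ is graded by weight.

A free module $S\cdot e$ on one homogeneous generator defines a line bundle $\cO\cdot e$. Its cohomology consists of $\Hrm^0_*=S\cdot e$ and of $\Hrm^n_*$. The latter is spanned by the monomials $v^{\beta}e$ with all $\beta_i<0$. Hence
\begin{equation}
\label{eq:line}
\text{if $e$ has weight $\leq0$, then $\Hrm^i_*(\cO\cdot e)$ vanishes in weights $>-\sigma$ for all $i>0$.}
\end{equation}

\begin{definition}
A vector bundle on $\PP^n$ is \emph{positive} if it has a left resolution, possibly infinite, by finite sums of line bundles $\cO\cdot e$ with $e$ of weight $\leq0$.
\end{definition}

Write $T^k(\cV)$ for the degree $k$ part of the quotient of $\operatorname{Sym}(\cV)$ by the ideal generated by $p$-th powers of local sections of $\cV$.

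\begin{lemma}
\label{lem:positive}
\begin{enumerate}
\item If $\cV$ is positive, then $\Hrm^i_*(\cV)$ vanishes in weights $>-\sigma$ for all $i>0$.
\item Tensor products of positive bundles are positive.
\item If $\cV^\vee$ is positive, then so is $T^k(\cV)^\vee$.
\end{enumerate}
\end{lemma}

\begin{proof}
In weights $>-\sigma$, \eqref{eq:line} identifies $\Hrm^i_*(\cV)$ with $\Hrm^{i+n}_*$ of the $n$-th syzygy, which is zero. This proves (1). For (2), tensor the resolutions.

For (3), consider the covariant functor $\Phi(\mathcal{L})=T^k(\mathcal{L}^\vee)^\vee$ on vector bundles. Choose a resolution of $\cV^\vee$ as in the definition, and let $\mathcal{L}_\bullet$ be the corresponding simplicial bundle under the Dold-Kan correspondence. On affine opens, $\mathcal{L}_\bullet\to\cV^\vee$ is a simplicial homotopy equivalence. Any functor preserves these, so $\Phi(\mathcal{L}_\bullet)$ resolves $\Phi(\cV^\vee)$. The monomial basis shows that $\Phi$ of a sum of line bundles is a sum of $k$-fold tensor products of those line bundles.
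\end{proof}

For $j>n$, put
\[
f_j=\sum_{i=0}^n v_i\,t_{j-i}^{p^i}\in S[t_1,t_2,\dots].
\]
For $m\geq1$, let $\cW_m$ be the trivial bundle with basis $t_{m-r}^{p^r}$ for $0\leq r<m$. Let $\cU_m$ be the sum of line bundles with generators $f_{m-k}^{p^k}$ for $0\leq k<m-n$; it is zero if $m\leq n$. The formula
\[
f_{m-k}^{p^k}=\sum_i v_i^{p^k}\,t_{m-k-i}^{p^{k+i}}
\]
defines a map $\cU_m\to\cW_m$. At any point of $\PP^n$ its matrix is in echelon form, with pivots given by powers of the first non-zero $v_i$. So $\cQ_m=\cW_m/\cU_m$ is a vector bundle.

\begin{lemma}
\label{lem:BR}
The bundle $\cQ_m^\vee$ is positive.
\end{lemma}

\begin{proof}
The generator $t_{m-r}^{p^r}$ has weight $p^m-p^r$, and $f_{m-k}^{p^k}$ has weight $p^m-p^k$. This settles the case $m\leq n$.

Let $m>n$ and $u=m-n$, the rank of $\cU_m$. Then $\cQ_m^\vee$ is the kernel of the surjection $\cW_m^\vee\to\cU_m^\vee$. The Buchsbaum-Rim complex of a surjection of vector bundles is exact \cite[Appendix A2.6]{Eis}. It gives a left resolution of $\cQ_m^\vee$ with terms
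\[
\Lambda^{u+1+j}(\cW_m^\vee)\otimes D^j(\cU_m)\otimes\det\cU_m,\qquad 0\leq j\leq n-1,
\]
where $D^j$ denotes divided powers. A generator of this term is a product of $u+1+j$ distinct generators of $\cW_m^\vee$ and $u+j$ generators of $\cU_m$. Its weight is therefore at most
\[
-(u+1+j)p^m+\sum_{r<m}p^r+(u+j)p^m=-p^m+\frac{p^m-1}{p-1}<0.\qedhere
\]
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}
\label{thm:vanishing}
In the category of $\cA$-comodules, the following hold.
\begin{enumerate}
\item $\cE_{c,w}(\cB,\cB)=0$ whenever $c<0$ and $w>-\sigma$.
\item The restriction $\cE_{0,*}(\cB,\cB)\to\cE_{0,*}(\Fp,\cB)=S$ along the unit is surjective.
\item $\Ext^s(\cB,\cB)$ is finite in each bidegree.
\end{enumerate}
\end{theorem}

\begin{proof}
By change of rings, we have to compute $\Ext_{\Lambda(n)}(\cB,\Fp)$. The Koszul resolution of $\Fp$ identifies it with the cohomology of $\Hom_S(K,S)$, where
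\[
K=S[t_1,t_2,\dots]\otimes\Lambda(\tau_{n+1},\tau_{n+2},\dots),\qquad d\tau_j=f_j.
\]
A functional on the part of $K$ of degree $i$ in the $\tau$'s has Chow degree $-i$. Part (3) already holds for this cochain complex.

Give $t_j$ and $\tau_j$ the auxiliary degree $p^j$. The differential preserves it, so $K=\bigoplus_dK_d$, where each $K_d$ is a bounded complex of finite free $S$-modules. Since $K_0=S$, part (2) follows. For (1), we may treat each $K_d$ separately.

We first compute the homology sheaves of $K$ on $\PP^n$. The sheaf $\cW=\bigoplus_m\cW_m$ of additive polynomials is an abelian restricted Lie algebra under the $p$-th power map. Its restricted enveloping algebra is $u(\cW)=\cO[t_1,t_2,\dots]$. The subsheaf $\cU=\bigoplus_m\cU_m$ is closed under $p$-th powers, and it is locally a direct summand. Apply the Poincar\'e-Birkhoff-Witt theorem to a local basis of $\cW$ containing the $f_j^{p^k}$. It shows that $u(\cW)$ is locally free over $u(\cU)$, and that $u(\cU)$ is locally the polynomial algebra on the $f_j$. Hence the Koszul complex $K$ is a resolution of $u(\cW/\cU)$.

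Let $\cV_d$ be the part of $u(\cW/\cU)$ of auxiliary degree $d$. By the same theorem, it is a vector bundle with a finite filtration whose associated graded is
\[
\bigoplus_{\sum k_mp^m=d}\ \bigotimes_m T^{k_m}(\cQ_m).
\]
By Lemmas \ref{lem:positive} and \ref{lem:BR}, $\Hrm^i_*(\cV_d^\vee)$ vanishes in weights $>-\sigma$ for all $i>0$.

The sheaves associated to $\Hom_S(K_d,S)$ form a right resolution of $\cV_d^\vee$. They are sums of line bundles with generators of weight $\leq0$. By \eqref{eq:line}, in weights $>-\sigma$ this resolution computes sheaf cohomology. In those weights we get
\[
\Hrm^i\big(\Hom_S(K_d,S)\big)\cong\Hrm^i_*(\cV_d^\vee)=0\qquad(i>0).\qedhere
\]
\end{proof}

\section{Homology of motivic fp-spectra}

In this section we show that, after a truncation and a tensor product with a finite complex, the homology of a motivic fp-spectrum is finitely built from $\cB$. From now on, ``motivic fp-spectrum'' means one of type $\leq n$.

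\subsection{Filtered spectra and their Adams spectral sequence}

\begin{recollection}
\label{rec:syn}
We use the following standard facts from \cite{GIKR,GWX,Pst,HRW}.

Put $(\Sigma^{c,w}Y)^k=\Sigma^{2w+c}Y^{k-w}$, and $\pi_{c,w}C=\pi_{2w+c}C^w$ for a graded spectrum $C$. The $\infty$-category $\cD$ of graded $\gr\tS$-modules is symmetric monoidally equivalent to Hovey's stable category of even $\BP_*\BP$-comodules. A comodule $N$ has $\pi_{c,w}N=\Ext^{-c,2w}(\BP_*,N)$. The unit is concentrated in weights $\geq0$, and its weight $0$ part is $\ZZ_{(p)}$.

The comodules $V_i=\BP_*/(p,\dots,v_i)$ are commutative algebras in $\cD$. With $V_{-1}$ the unit and $v_0=p$, there are cofibre sequences
\begin{equation}
\label{eq:koszul}
\Sigma^{0,p^i-1}V_{i-1}\xrightarrow{v_i}V_{i-1}\to V_i.
\end{equation}
Modules over their colimit $V_\infty=\Fp$ form the stable category of $P$-comodules, that is, the homotopy category of complexes of injective $P$-comodules.

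Let $H$ be the commutative $V_\infty$-algebra given by the cofree comodule $P$. Then $\pi_{*,*}H=\Fp$ and $\pi_{*,*}(H\otimes H)=\cA$. We write
\[
\Hrm(C)=\pi_{*,*}(H\otimes C),\qquad \Hrm(Y)=\Hrm(\gr Y).
\]
These are $\cA$-comodules. We have $\Hrm(V_i)=\Lambda(\tau_0,\dots,\tau_i)$ and $\Hrm(\tB)=\cB$.

By an \emph{even complex} we mean a non-zero finite complex $F$ with cells in even non-negative degrees. It is the realization of a filtered module $\tF$ with one cell $\Sigma^{0,k}\tS$ for each $2k$-cell of $F$. We have $\gr\tF=\BP_*F$, and $\Hrm(\tF)=\Hrm_*(F;\Fp)$ is a $P$-comodule. Likewise, $\tau_{\geq2*}\MU$ is built from cells $\Sigma^{0,k}\tS$.
\end{recollection}

\begin{lemma}
\label{lem:finite}
Let $Y$ be a motivic fp-spectrum with $M(Y)$ in Chow degrees $[a,b]$ and weights $\geq w$. Then the groups $\pi_{c,k}\gr Y$ are finitely generated over $\ZZ_p$, and they vanish unless $c\in[a,b]$ and $k\geq w$. Each $Y^k$ is bounded below and of finite type.
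\end{lemma}

\begin{proof}
Since $\gr Y$ is bounded below in weight, \eqref{eq:koszul} shows for $i\geq1$ that in any fixed weight, $\gr Y\otimes V_{i-1}$ is a finite extension of objects $\Sigma^{0,j}\gr Y\otimes V_i$ with $j\geq0$. So $\gr Y/p$ has finite homotopy groups, lying in the stated range. The first claim follows by $p$-completeness. The second follows since $Y^k=\varprojlim_j Y^k/Y^j$.
\end{proof}

\begin{recollection}
Let $Y$ be a filtered $\tS$-module and $Z$ a motivic fp-spectrum. The $H$-Adams resolution of $\gr Z$ gives the algebraic Novikov spectral sequence
\begin{equation}
\label{eq:adams}
\cE_{c,w}\big(\Hrm(Y),\Hrm(Z)\big)\Rightarrow[\Sigma^{c,w}\gr Y,\gr Z]_{\cD}.
\end{equation}
Its differentials lower $c$ by one and preserve $w$. It converges conditionally, because $\gr Z$ is $p$-complete, of finite type and bounded below in weight, and its weight truncations modulo $p$ are finite extensions of $H$-modules. If the $E_2$-page is finite in each tridegree, it converges strongly \cite[Theorem 7.1]{Boa}.
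\end{recollection}

\begin{lemma}
\label{lem:lifting}
Suppose that the $E_2$-page of \eqref{eq:adams} is finite in each tridegree, and that it vanishes for $c<c_0$, $w\geq w_0$. Then for $w\geq w_0$:
\begin{enumerate}
\item every map $\Sigma^{c,w}Y\to Z$ with $c<c_0$ is null,
\item every map $\Sigma^{c_0,w}\gr Y\to\gr Z$ lifts to a map $\Sigma^{c_0,w}Y\to Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
By strong convergence, the abutment of \eqref{eq:adams} vanishes in the same range. As $Z$ is complete, the spectrum of maps $\Sigma^{c,w}Y\to Z$ is the limit of a tower whose $k$-th layer, for $k\geq0$, has
\[
\pi_i=[\Sigma^{c+i-2k,w+k}\gr Y,\gr Z]_{\cD}.
\]
In case (1), every layer has $\pi_0=0$. So $\pi_0$ of each stage vanishes and the maps on $\pi_1$ are surjective, which gives the claim. In case (2), every layer has $\pi_{-1}=0$, so a class in the first stage lifts through the tower.
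\end{proof}

\subsection{Truncation}

For a filtered spectrum $Y$, put $(f_wY)^k=Y^{\max(k,w)}$. This is the coreflection onto filtered spectra which are constant in weights $\leq w$. Since $\tS$ is constant in weights $\leq0$, the functor $f_w$ lifts to $\tS$-modules. The associated graded of $f_wY$ is the part $(\gr Y)_{\geq w}$ of weight $\geq w$.

\begin{definition}
A motivic fp-spectrum $Y$ is \emph{narrow at $w$} if $M(Y)$ is concentrated in weights $[w,w+\sigma)$.
\end{definition}

\begin{lemma}
\label{lem:truncation}
Let $Y$ be a filtered $\tS$-module with $\varprojlim Y^k=0$. Suppose that in weights $\geq w$, the object $\gr Y\otimes V_n$ vanishes, and the groups $\pi_{c,k}\gr Y$ are finitely generated over $\ZZ_p$ and vanish unless $c\in[a,b]$. Then $f_wY$ is a motivic fp-spectrum, narrow at $w$, and $M(f_wY)$ lies in Chow degrees $[a,b+n+1]$.
\end{lemma}

\begin{proof}
Put $C=\gr Y$. By \eqref{eq:koszul}, $V_n$ is a finite extension of objects $\Sigma^{c,k}V_0$ with $0\leq c\leq n$ and $0\leq k\leq\sigma$. So $M(f_wY)$ is finite in each weight, and it lies in weights $\geq w$ and in the stated Chow degrees. In the cofibre sequence
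\[
C_{\geq w}\otimes V_n\to C\otimes V_n\to C_{<w}\otimes V_n,
\]
the last two terms vanish in weights $\geq w+\sigma$. Hence so does the first. Finally, each level of $f_wY$ is a limit of $p$-complete spectra.
\end{proof}

By Lemma \ref{lem:finite}, this applies to any motivic fp-spectrum once $w$ is large.

\subsection{Homology of narrow objects}

We need finite complexes on which a given finite part of the Steenrod algebra acts freely.

\begin{lemma}
\label{lem:smith}
For every $m$ there is an even complex $F$ such that $\Hrm_*(F;\Fp)$ is cofree over $P(m)$.
\end{lemma}

\begin{proof}
Let $W$ be the reduced homology of $\mathbf{CP}^d$, with $d=p^m$. The elements $t_1,\dots,t_m$, or their conjugates, are matrix coefficients of $W$. So $\operatorname{Spec}P(m)$ is a closed subgroup scheme of $\GL(W)$, and it lies in the $m$-th Frobenius kernel $G$.

Let $\lambda=(p^m-1)(d-1,\dots,1,0)$. The simple $\GL(W)$-module of highest weight $\lambda$ is the Steinberg module, which is simple and projective over $G$ \cite[II.10.2]{Jan}. It is a composition factor of $W^{\otimes k}$ for $k=|\lambda|$, since the Schur function $s_\lambda$ occurs in the character of $W^{\otimes k}$. Its isotypic component over $G$ is thus a non-zero direct summand of $W^{\otimes k}$. This summand is cut out by a block idempotent of $G$, so it is a summand over the connected group $\GL(W)$. It is projective over $G$, hence cofree over $P(m)$.

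The map from $\Fp[\Sigma_k]$ to $\operatorname{End}_{\GL(W)}(W^{\otimes k})$ is surjective \cite{DP}. So the projection onto our summand lifts to an idempotent of $\ZZ_p[\Sigma_k]$, which splits off a summand of the $p$-completion of $(\mathbf{CP}^d)^{\otimes k}$. That summand has finitely many cells, all of even dimension. It is the $p$-completion of an even complex, because the attaching maps lie in odd homotopy groups of even complexes, and these are finite.
\end{proof}

\begin{proposition}
\label{prop:homology}
There is an even complex $F$, depending only on $p$ and $n$, with the following property. Let $Y$ be narrow at $w$, with $M(Y)$ in Chow degrees $[a,b]$. Then, in the derived category of $\cA$-comodules, $\Hrm(Y\otimes\tF)$ is a finite iterated extension of objects
\[
\cB\langle s,k\rangle[c]\qquad\text{with}\qquad k\geq w,\quad a\leq c\leq b+n+1.
\]
\end{proposition}

\begin{proof}
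Put $C=\gr Y$ and $T=C\otimes V_n$. The complex $F$ will be a product $F_1\otimes F_2$, and we proceed in four steps.

\emph{Step 1: splitting $T$.} The $V_n$-module $T$ is concentrated in $\sigma$ consecutive weights. So its module structure factors through the quotient ring $(V_n)_{<\sigma}$. Since $\sigma<p^{n+1}-1$, \eqref{eq:koszul} shows that $(V_n)_{<\sigma}\simeq(V_\infty)_{<\sigma}$. Thus $T$ is a $V_\infty$-module.

Filtering by weight exhibits $T$ as a finite extension of $V_\infty$-modules $\Sigma^{c,k}H$ with $k\in[w,w+\sigma)$. It is therefore represented by a bounded complex of cofree $P$-comodules, with finitely many cogenerators, all in these weights. The differentials are matrices of reduced power operations of weight $<\sigma$. Choose $m_1$ so that all such operations lie in the dual of $P(m_1)$. Then $T=P\cot_{P(m_1)}T_0$ for a finite complex $T_0$ of $P(m_1)$-comodules.

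Let $F_1$ be given by Lemma \ref{lem:smith} for $m_1$. We have
\[
T\otimes\gr\tF_1\simeq P\cot_{P(m_1)}\big(T_0\otimes\Hrm_*F_1\big).
\]
As $\Hrm_*F_1$ is cofree over $P(m_1)$, the shear isomorphism allows us to replace the coaction on $T_0$ by the trivial one. A complex of vector spaces splits, so $T\otimes\gr\tF_1$ is a finite sum of shifts of $H$.

\emph{Step 2: a bound on $\Ext$.} Let $F'$ be any even complex, let $2d$ be the dimension of $F_1\otimes F'$, and put $N=\Hrm(Y\otimes\tF_1\otimes\tF')$. By Step 1, the comodule $N\otimes\Hrm(V_n)$ is cofree. It has finitely many cogenerators, in Chow degrees $[a,b]$ and weights $[w,w+\sigma+d)$. From \eqref{eq:koszul} we get short exact sequences
\[
0\to N\otimes\Hrm(V_{i-1})\to N\otimes\Hrm(V_i)\to\Sigma^{1,p^i-1}N\otimes\Hrm(V_{i-1})\to0.
\]
Their connecting maps on $\Ext$ raise $s$ by $1$, raise the weight by $p^i-1$, and preserve the Chow degree. By descending induction on $i$ and ascending induction on $s$, each $\Ext^s(\Fp,N)$ is finite, and it is concentrated in Chow degrees $c$ and weights $k$ with
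\begin{equation}
\label{eq:slope}
a\leq c\leq b,\qquad w\leq k<w+\sigma+d+s(p^n-1).
\end{equation}

\emph{Step 3: reduction to an exterior algebra.} First take $F'=\sph$. The cases $s=0,1$ of \eqref{eq:slope} show that $\Hrm(Y\otimes\tF_1)$ is the kernel of a map of finitely cogenerated cofree comodules, given by operations whose weights are bounded independently of $Y$. Choose $m\geq n$ so that all such operations lie in the dual of $A(m)$. Then
\[
\Hrm(Y\otimes\tF_1)=\cA\cot_{A(m)}N_0
\]
for a finite $A(m)$-comodule $N_0$.

Let $F_2$ be given by Lemma \ref{lem:smith} for $m$, and put $F=F_1\otimes F_2$. As an $A(m)$-comodule, $\Hrm_*F_2$ is a sum of shifts of $P(m)=A(m)\cot_{\Lambda(m)}\Fp$. By the projection formula,
\[
\Hrm(Y\otimes\tF)=\cA\cot_{\Lambda(m)}N_1
\]
for a finite $\Lambda(m)$-comodule $N_1$. By change of rings, $\Ext_{\Lambda(m)}(\Fp,N_1)$ satisfies \eqref{eq:slope}, now with $F'=F_2$.

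\emph{Step 4: Koszul duality.} The objects $\Fp\langle s,k\rangle$ generate the bounded derived category of finite $\Lambda(m)$-comodules. There are no maps between them in non-zero degree, and those in degree zero form the ring $S_m$. This gives the Bernstein-Gelfand-Gelfand equivalence with the bounded derived category of finitely generated bigraded $S_m$-modules \cite{BGS}. It sends $N_1$ to a complex whose $c$-th homology is $\cE_{c,*}(\Fp,N_1)$. It sends $\Lambda(m)\cot_{\Lambda(n)}\Fp$ to $S=S_m/(v_{n+1},\dots,v_m)$.

By \eqref{eq:slope}, these homology modules lie in weights $\geq w$ and vanish unless $c\in[a,b]$. The upper bound in \eqref{eq:slope} also shows that $v_j$ acts nilpotently on them for $j>n$, because $v_j$ has $s=1$ and weight $p^j-1>p^n-1$. So each of them has a finite filtration whose quotients are finitely generated $S$-modules in weights $\geq w$. Each quotient has a finite free resolution over $S$ of length $\leq n+1$, with generators of weight $\geq w$.

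Thus $N_1$ is a finite extension of objects $(\Lambda(m)\cot_{\Lambda(n)}\Fp)\langle s,k\rangle[c]$ with $k\geq w$ and $a\leq c\leq b+n+1$. Applying the exact functor $\cA\cot_{\Lambda(m)}-$ finishes the proof.
\end{proof}

\section{Characterization of the thick subcategory}

In this section we prove Theorem \ref{thm:main}. The implication $(2\Rightarrow3)$ is trivial, so we begin with the other easy one.

\begin{proof}[Proof of Theorem \ref{thm:main}, implication $(1\Rightarrow2)$]
Every object of $\Thick(\BPn{n})$ is a retract of a spectrum obtained from $0$ by attaching finitely many shifts of $\BPn{n}$. Motivic fp-spectra are closed under cones. So it suffices to show that if $Z$ is a motivic fp-spectrum, then every map $\Sigma^t\BPn{n}\to|Z|$ is the realization of a map $\Sigma^{c,k}\tB\to Z$, for some $c$ and $k$ with $2k+c=t$.

The given map is adjoint to a map from $\Sigma^{c,k}\tB$ to the constant filtered spectrum $|Z|$. The obstruction to lifting it to $Z$ is a map to $Q$, where $Q^w=|Z|/Z^w$. By Lemma \ref{lem:finite}, there is a $b$ such that $\pi_iQ^w=0$ for all $w$ and all $i\geq2w+b$.

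The spectrum $\BPn{n}$ is the $p$-completion of the quotient of $\MU$ by a regular sequence. So $\tB$ is, up to $p$-completion, built from cells of Chow degree $\geq0$. As $Q$ is $p$-complete, $[\Sigma^{c,k}\tB,Q]=0$ once $c\geq b$. This holds for $k\ll0$.
\end{proof}

For the remaining implication we fix $F$ as in Proposition \ref{prop:homology}.

\begin{notation}
Let $Y$ and $Y'$ be motivic fp-spectra. We write $Y\rightsquigarrow Y'$ if, for some $w$, there is a map $f_wY\to Y'$ whose realization has cofibre in $\Thick(\BPn{n})$.
\end{notation}

\begin{lemma}
\label{lem:arrow}
The cofibre of $|f_wY|\to|Y|$ lies in $\Thick(\BPn{n})$. Moreover:
\begin{enumerate}
\item if $Y\rightsquigarrow Y'$, then the required map exists for all large $w$,
\item $Y\rightsquigarrow f_wY$ for all large $w$, and the relation $\rightsquigarrow$ is transitive,
\item if $Y\rightsquigarrow Y'$, then $Y\otimes\tF\rightsquigarrow Y'\otimes\tF$.
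\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:finite}, the cofibre has finitely many non-zero homotopy groups, each finitely generated over $\ZZ_p$. So it lies in the thick subcategory generated by $\ZZ_p=\BPn{n}/(v_1,\dots,v_n)$. This gives (1). It also gives (2), since two maps can be composed after applying $f_w$ for $w$ large.

For (3), the map $f_wY\otimes\tF\to Y\otimes\tF$ is an equivalence in large weights, and $\Thick(\BPn{n})$ is closed under tensoring with $F$.
\end{proof}

\begin{proposition}
\label{prop:step}
Let $Y$ be a motivic fp-spectrum with $M(Y)$ in Chow degrees $\geq a$. Then $Y\otimes\tF\rightsquigarrow Y_1$ for some $Y_1$ with $M(Y_1)$ in Chow degrees $\geq a+1$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:truncation} and \ref{lem:arrow}, we may assume that $Y$ is narrow. Put $Z=Y\otimes\tF$ and $N=\Hrm(Z)$. By Proposition \ref{prop:homology}, $N$ is an extension of finitely many objects $\cB\langle s,k\rangle[c]$ with $c\geq a$. Let $w_0$ be at least as large as all the weights $k$ which occur, and large enough for Lemma \ref{lem:truncation} to apply to $Z$.

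We claim that for $w\geq w_0$:
\begin{enumerate}
\item[(i)] $\cE_{c,w}(\cB,N)=0$ and $\cE_{c,w}(\Fp,N)=0$ for $c<a$,
\item[(ii)] the restriction $\cE_{a,w}(\cB,N)\to\cE_{a,w}(\Fp,N)$ is surjective.
\end{enumerate}
For each of the objects $\cB\langle s,k\rangle[c]$, this follows from Theorem \ref{thm:vanishing}. Property (i) is closed under extensions. Given (i), the functor $\cE_{a,w}(\cB,-)$ is right exact on these extensions, so (ii) is closed under extensions too. This proves the claim. In the same way, both $\Ext$-groups are finite in each tridegree.

Now compare the spectral sequences \eqref{eq:adams} for the sources $\tB$ and $\tS$. By (i), all classes of bidegree $(a,w)$ are permanent cycles in both. So the map between them is surjective on $E_\infty$ in this bidegree, by (ii). By strong convergence, it is surjective on abutments. Together with Lemma \ref{lem:lifting}, this shows that for $w\geq w_0$, every class in $\pi_{a,w}\gr Z$ is the image of $1$ under some map $\Sigma^{a,w}\tB\to Z$. Such a map lifts to $Z'=f_{w_0}Z$, since its source is constant in weights $\leq w_0$.

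The homotopy of $\gr Z'$ lies in Chow degrees $\geq a$. By \eqref{eq:koszul}, the same holds for $M(Z')$, and $\pi_{a,*}\gr Z'$ surjects onto the part of $M(Z')$ of Chow degree $a$. That part is finite. So there is a map
\[
\bigoplus_{i=1}^r\Sigma^{a,w_i}\tB\to Z'
\]
which is surjective on $M$ in Chow degree $a$. Its cofibre $Y_1$ has $M(Y_1)$ in Chow degrees $\geq a+1$, and the map $Z'\to Y_1$ shows that $Z\rightsquigarrow Y_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, implication $(3\Rightarrow1)$]
By the thick subcategory theorem \cite{HS}, any finite complex of type $0$ generates the $p$-local sphere. So a $p$-complete spectrum lies in $\Thick(\BPn{n})$ as soon as its tensor product with such a complex does. It is therefore enough to show that if $Y$ is a motivic fp-spectrum, then $|Y|\otimes F^{\otimes j}\in\Thick(\BPn{n})$ for some $j$.

Suppose that $M(Y)$ lies in Chow degrees $[a,b]$. Put
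\[
r=b-a+2n+3,\qquad Y'=Y\otimes\tF^{\otimes r}.
\]
The cells of $\tF$ have Chow degree $0$, so $M(Y')$ also lies in Chow degrees $[a,b]$. Apply Proposition \ref{prop:step} $r$ times and truncate. We obtain $Y'\rightsquigarrow Z$, where $Z$ is narrow and $M(Z)$ lies in Chow degrees $\geq a+r$. By Proposition \ref{prop:homology}, $\Hrm(Z\otimes\tF)$ is an extension of finitely many objects
\[
\cB\langle s',k'\rangle[c'],\qquad c'\geq a+r=b+2n+3.
\]

Choose $w$ larger than all of these $k'$. Choose it also so large that $U=f_wY'$ is narrow at $w$ and admits a map $g\colon U\to Z$ whose realization has cofibre in $\Thick(\BPn{n})$. By Lemma \ref{lem:truncation}, $M(U)$ lies in Chow degrees $\leq b+n+1$. Since $F$ does not depend on $w$, Proposition \ref{prop:homology} applies again. It shows that $\Hrm(U\otimes\tF)$ is an extension of finitely many objects
\[
\cB\langle s,k\rangle[c],\qquad c\leq b+2n+2,\quad k\geq w.
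\]
We have $c-c'<0$ and $k-k'\geq0$ for all pairs. By Theorem \ref{thm:vanishing},
\[
\cE_{i,j}\big(\Hrm(U\otimes\tF),\Hrm(Z\otimes\tF)\big)=0\qquad\text{for }i\leq0,\ j\geq0,
\]
and the $\Ext$-groups between these two comodules are finite in each tridegree. By Lemma \ref{lem:lifting}, the map $g\otimes\tF$ is null.

Hence $\Sigma|U|\otimes F$ is a retract of the cofibre of $|g|\otimes F$, which lies in $\Thick(\BPn{n})$. By Lemma \ref{lem:arrow}, the spectrum $|Y'|\otimes F=|Y|\otimes F^{\otimes r+1}$ lies there too.
\end{proof}

\section{Applications}

We end by deducing the remaining statements of the introduction.

\begin{proof}[Proof of Corollary \ref{cor:applications}, part (1)]
Hahn, Raksit and Wilson \cite{HRW} construct a complete, $p$-complete filtered $\tS$-module $Y$ with colimit $\mathrm{TC}(\ell)^\wedge_p$. It is the fibre of a map between filtrations on $\mathrm{TC}^-(\ell)$ and $\mathrm{TP}(\ell)$. They prove that at every prime, the mod $(p,v_1,v_2)$ syntomic cohomology $\pi_{*,*}(\gr Y\otimes V_2)$ is finite.

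It remains to see that $\gr Y$ is bounded below in weight. If $C\in\cD$ is bounded below in weight and $i\geq1$, then $C\otimes V_{i-1}$ is $v_i$-complete. This property of $C$ passes to limits, since $V_{i-1}$ is dualizable. The associated gradeds of $\mathrm{TC}^-$ and $\mathrm{TP}$ are the limits of their Nygaard quotients, which are bounded below in weight. So $\gr Y$ has the property. A lower bound on the weights of $\gr Y\otimes V_2$ thus passes to $\gr Y\otimes V_1$, then to $\gr Y/p$, and then to $\gr Y$.

Theorem \ref{thm:main} now applies to $\mathrm{TC}(\ell)^\wedge_p$. The cyclotomic trace from $\mathrm{K}(\ell_p)^\wedge_p$ has cofibre $\Sigma^{-1}\ZZ_p$ \cite{AR}, which gives the claim for $K$-theory.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:applications}, part (2)]
Put
\[
Y^w=\Tot\,\tau_{\geq2w}\big(X\otimes E^{\otimes\bullet+1}\big).
\]
This is a complete filtered $\tS$-module, since $\tS$ maps naturally to $\tau_{\geq2*}A$ for every even $p$-local $\mathbf{E}_\infty$-ring $A$ \cite{HRW}. The map $Y^w\to L_nX$ is an isomorphism on homotopy in degrees $\geq2w$. The object $\gr Y$ is a totalization of modules over $E_*$, in which $v_n$ is invertible modulo $(p,\dots,v_{n-1})$. As $V_n$ is dualizable, $\gr Y\otimes V_n=0$.

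The group $\pi_{-s,w}\gr Y$ is $\Ext^{s,2w}_{E(n)_*E(n)}(E(n)_*,E(n)_*X)$. It vanishes unless $2p-2$ divides $2w$. It also vanishes for $s>n^2+n$, because $p>n+1$ \cite[Theorem 5.1]{HSa}. Since $2p-2>n^2+n$, the $E(n)$-based Adams spectral sequence collapses, with at most one non-zero group in each stem. So each non-zero group $\pi_{-s,w}\gr Y$ equals $\pi_{2w-s}L_nX$.

In large degrees, $X\to L_n^fX\simeq L_nX$ is an isomorphism on homotopy, by \cite{MR}; see \cite[Theorem 3.1.3]{HW}. Hence the groups $\pi_{-s,w}\gr Y$ are finitely generated over $\ZZ_p$ for large $w$. By Lemma \ref{lem:truncation} and Theorem \ref{thm:main}, $Y^w\in\Thick(\BPn{n})$ for large $w$. The spectra $X$ and $Y^w$ are bounded below and of finite type, and they have equivalent highly connected covers. So $X\in\Thick(\BPn{n})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:applications}, part (3)]
Define $Y$ as in the previous proof, with $X=\sph$ and with $K(n)$-local tensor powers of $E$. Again $\gr Y\otimes V_n=0$. Now
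\[
\pi_{-s,w}\gr Y=\Hrm^s(\mathbf{G}_n,E_{2w}).
\]
These groups vanish for $s>n^2$, since $(p-1)\nmid n$. They are finitely generated over $\ZZ_p$, by the finiteness assumption and $p$-completeness. By Lemma \ref{lem:truncation} and Theorem \ref{thm:main}, $Y^0\in\Thick(\BPn{n})$. As $Y^0$ is bounded below and of finite type, the same holds for $\tau_{\geq0}Y^0\simeq\tau_{\geq0}L_{K(n)}\sph$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $X$ be such a spectrum, and consider the classical Adams spectral sequence for maps $X\to\BPn{n}$. By change of rings, its $E_2$-page is $\Ext_{\Lambda(n)}(\Hrm_*\BPn{n},\Fp)$.

As a $\Lambda(n)$-comodule, $\Hrm_*\BPn{n}$ is $\cB$, graded by topological degree. At $p=2$, take $t_j=\zeta_j^2$ and $\tau_j=\zeta_{j+1}$, where the $\zeta_j$ are the conjugate Milnor generators. The relation $\tau_j^2=t_{j+1}$ does not affect the action of the derivations $Q_i$ on the basis of monomials which are square-free in the $\tau_j$.

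So the stem $-1$ of the $E_2$-page is made up of the groups $\cE_{c,w}(\cB,\cB)$ with $2w+c=-1$. These vanish for $c>0$, as the complex $\Hom_S(K,S)$ does. If $c<0$, then $w\geq0$, and they vanish by Theorem \ref{thm:vanishing}. The $E_2$-page is finite in each bidegree, so the spectral sequence converges strongly. The given isomorphism on cohomology is therefore a permanent cycle, and it is induced by a map $X\to\BPn{n}$. This map is an equivalence, since both spectra are bounded below and $p$-complete.
\end{proof}

\end{document}
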